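\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbf H}
\newcommand{\mf}{\mathfrak}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Gauss Maps, Zariski Closures and Maximal Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Zariski closures of all discrete groups which act cocompactly on a complete spacelike $p$-dimensional submanifold of the pseudo-hyperbolic space $\HH^{p,q}$. No hyperbolicity is assumed, and $p$ and $q$ are arbitrary. The invariant maximal submanifold of such a group splits canonically into irreducible factors. On each factor the closure is the full orthogonal group, or a general linear group, or the isometry group of the non-compact dual of a symmetric $R$-space, up to components. This extends Benoist's density theorem for divisible convex sets to the groups studied by Beyrer and Kassel. In particular, each of these groups is virtually a product of a free abelian group, a semisimple lattice and Zariski dense subgroups of orthogonal and special linear groups. The proof rests on a classification of Berger type for Gauss maps of maximal submanifolds, and it also applies to quotients of finite volume.
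\end{abstract}
\maketitle

\section{Introduction}

We treat three questions about pseudo-hyperbolic space, each of which leads to the next:
\begin{itemize}
\item[(i)] Which totally geodesic subspaces of the Grassmannian are generated by Gauss maps of maximal submanifolds?
\item[(ii)] Which algebraic groups are Zariski closures of groups acting cocompactly on spacelike submanifolds?
\item[(iii)] How do these discrete groups decompose into irreducible pieces?
\end{itemize}

Let $V$ be a real vector space with a symmetric bilinear form of signature $(p,q+1)$, where $p\ge1$ and $q\geq 0$. The quadric
\[\HH(V):=\{x\in V\mid \la x,x\ra=-1\}\]
is the double cover of the pseudo-hyperbolic space $\HH^{p,q}$. A \emph{spacelike submanifold} will always mean a connected smooth $p$-dimensional submanifold of $\HH(V)$ whose induced metric is Riemannian and complete. It is \emph{maximal} if its mean curvature vanishes. A discrete subgroup $\Gamma<\mathrm O(V)$ is \emph{spacelike cocompact} if it acts cocompactly on some spacelike submanifold. For $p\ge2$ this submanifold can be chosen maximal, by a theorem of Seppi, Smith and Toulisse \cite{SST}.

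This class of groups contains the images of maximal representations of closed surface groups in $\mathrm{SO}_0(2,q+1)$, the holonomy groups of globally hyperbolic anti-de Sitter manifolds with compact Cauchy hypersurfaces, and the groups dividing properly convex cones. Beyrer and Kassel \cite{BK} showed that, for $p\geq2$ and in the absence of infinite nilpotent normal subgroups, the corresponding representations fill entire components of the representation variety. They thus form higher-dimensional analogues of higher Teichm\"uller spaces.

Their Zariski closures are known in several special situations. For closed hyperbolic surfaces they are described by work of Burger, Iozzi and Wienhard \cite{BIW} and of Hamlet and Pozzetti \cite{HP}. Benoist \cite{Ben} proved that a group dividing an indecomposable, non-symmetric properly convex domain is Zariski dense. Glorieux and Monclair \cite[Prop.~1.4]{GM} proved that for $q=1$ a Gromov hyperbolic spacelike cocompact group is Fuchsian or Zariski dense. Zariski dense examples for larger $q$ are constructed in \cite{BK}. The question of which other closures occur comes up in Bogachev's work on limit spheres of class $C^1$ \cite[Sec.~9]{Bog}. We give the classification in every signature and without any assumption on $\Gamma$.

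We begin with (i), where no group is present. Let $M$ be a maximal submanifold. Its Gauss map $x\mapsto T_xM$ takes values in the symmetric space of $\mathrm O(V)$, so its derivatives can be viewed as elements of $\mf{so}(V)$. They generate a Lie algebra $\mf h(M)$, which we call the \emph{Gauss algebra} of $M$. We say that $M$ is \emph{full} if it spans $V$. A full maximal submanifold is uniquely a product of \emph{irreducible} ones, and its Gauss algebra is the direct sum of those of the factors (Proposition \ref{Decomp}). Among the irreducible ones are the non-compact duals of the symmetric $R$-spaces, which we call \emph{standard symmetric submanifolds} (Example \ref{Standard}).

\begin{theorem}\label{Berger}
Let $M\subset\HH(V)$ be an irreducible maximal submanifold, and let $H<\mathrm O(V)$ be the connected subgroup with Lie algebra $\mf h(M)$. Then at least one of the following holds:
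\begin{itemize}
\item[(a)] The second fundamental form of $M$ is parallel, $M$ is an orbit of $H$, and $M$ is congruent to a standard symmetric submanifold.
\item[(b)] $H=\mathrm{SO}_0(V)$.
\item[(c)] There is a splitting $V=E\oplus E^*$ into isotropic subspaces such that $H=\mathrm{GL}^+(E)$, and $M$ projects diffeomorphically onto a properly convex open cone in $E$.
\end{itemize}
\end{theorem}
(The proof occupies Section \ref{SecClass} and Appendix \ref{AppSpheres}.)

Our answer to (ii) is that the Gauss algebra already determines the Zariski closure.

\begin{theorem}\label{Closure}
Let $M\subset \HH(V)$ be a maximal submanifold with linear span $V_M$, and let $\Gamma<\mathrm O(V)$ be a discrete group preserving $M$ such that $\Gamma\backslash M$ has finite volume. Then the identity component of the Zariski closure of $\Gamma$ is
\[H_1\times\dots\times H_r\times K_0 .\]
Here $H_1,\dots,H_r$ are the groups attached by Theorem \ref{Berger} to the irreducible factors of $M\subset\HH(V_M)$, and $K_0$ is a compact group acting on the negative definite space $V_M^\perp$.
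\end{theorem}
(This is established in Subsection \ref{SubsecDensity}. Identity components refer to the Lie topology.)

Thus a group of finite covolume on an irreducible maximal submanifold is, up to finite index, Zariski dense in $\mathrm{SO}(p,q+1)$, or Zariski dense in $\mathrm{GL}(p,\R)$, or a lattice in its own Zariski closure. From this we obtain the answer to (iii).

\begin{corollary}\label{CorProduct}
Let $p\geq 2$. Every spacelike cocompact group has a subgroup of finite index isomorphic to
\[\Z^k\times\Lambda\times\Gamma_1\times\dots\times\Gamma_s\qquad(k,s\ge0).\]
Here $\Lambda$ is a cocompact lattice in a connected, possibly trivial, semisimple Lie group. Each $\Gamma_i$ is either a Zariski dense spacelike cocompact subgroup of some $\mathrm{SO}_0(p_i,q_i+1)$, or a Zariski dense subgroup of some $\mathrm{SL}(p_i,\R)$ which divides a properly convex domain.
\end{corollary}

Density can therefore be read off from the abstract group. In particular, the following statement holds throughout the components found in \cite{BK}.

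\begin{corollary}\label{CorDense}
Let $p\ge2$ and let $\Gamma<\mathrm O(p,q+1)$ be spacelike cocompact. Assume that no subgroup of finite index in $\Gamma$ is isomorphic to a direct product of two infinite groups or to a cocompact lattice in a connected semisimple Lie group. Then the identity component of the Zariski closure of $\Gamma$ is conjugate to $\mathrm{SO}_0(p,l+1)\times K_0$, where $1\le l\le q$ and $K_0<\mathrm{SO}(q-l)$.
\end{corollary}

In Lorentzian signature the list is very short, and the hyperbolicity assumption in the theorem of Glorieux and Monclair can be removed as follows.

\begin{corollary}\label{CorAdS}
Let $p\geq2$ and let $\Gamma<\mathrm O(p,2)$ be spacelike cocompact. Then the identity component of its Zariski closure is conjugate to $\mathrm{SO}_0(p,2)$, to $\mathrm{SO}_0(p,1)$, or to $\mathrm{SO}_0(a,1)\times\mathrm{SO}_0(p-a,1)$ with $0<a<p$.
\end{corollary}
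(The three corollaries are deduced in Subsection \ref{SubsecCor}.)

Our arguments use neither limit sets nor proximal elements. Theorem \ref{Berger} follows the pattern ``symmetric or transitive on a sphere'' of the Berger--Simons holonomy theorem \cite{Sim} and of its versions for normal holonomy, such as \cite{CDO}. The two alternatives are made explicit by means of the classifications of Ferus \cite{Fer} and of Montgomery--Samelson and Borel \cite{MS,Bor}. Theorem \ref{Closure} combines the harmonicity of the Gauss map, which goes back to Ruh and Vilms \cite{RV}, with a Bochner argument of the kind familiar from the theory of harmonic metrics \cite{Cor}.

The article is organized as follows. Section \ref{SecPrelim} contains the structure equations and the basic examples. In Section \ref{SecGauss} we introduce the Gauss algebra, compute its normalizer and prove the decomposition into irreducible factors. Section \ref{SecClass} classifies the irreducible factors, and Section \ref{SecZar} applies the result to discrete groups. A linear algebra argument which rules out five families of transitive groups on spheres is placed in Appendix \ref{AppSpheres}.

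\section{Preliminaries on maximal submanifolds}\label{SecPrelim}

We first record the global facts that we need, then set up the local formalism, and finally describe three constructions of examples.

\subsection{Spacelike submanifolds and their automorphisms}\label{SubsecGraphs}
Let $M$ be a spacelike submanifold, which for the moment need only be immersed, and let $P\subset V$ be a positive definite $p$-plane. The orthogonal projection $M\to P$ does not decrease lengths. By completeness it is a covering, hence a diffeomorphism. So $M$ is the graph of a map $P\to P^\perp$ whose differential has norm less than $1$. In particular, $M$ is closed, embedded and contractible, and
\begin{equation}\label{Chord}
\la x-y,x-y\ra>0\qquad(x,y\in M,\ x\neq y).
\end{equation}
Since $M\cap(-M)=\emptyset$, a subgroup of $\mathrm{PO}(V)$ preserving the image of $M$ in projective space lifts to a group preserving $M$. Nothing is lost, therefore, by working in the quadric. The closed group $\Aut(M):=\{g\in\mathrm O(V)\mid gM=M\}$ acts properly on $M$, because the Gauss map is equivariant and $\mathrm O(V)$ acts properly on its symmetric space.

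We use two analytic results.

\begin{theorem}[Seppi--Smith--Toulisse {\cite[Thm.~A]{SST}}; see also {\cite[Sec.~1]{BK}}]
If $p\ge2$, then the asymptotic boundary of a spacelike submanifold is the asymptotic boundary of exactly one maximal submanifold.
\end{theorem}

Suppose that $\Gamma$ acts cocompactly on a spacelike submanifold $M_0$. By uniqueness it preserves the maximal submanifold $M$ with the same boundary, and it acts cocompactly on $M$ as well. Indeed, by Selberg's lemma we may assume that $\Gamma$ is torsion-free. Then $\Gamma\backslash M$ and $\Gamma\backslash M_0$ are homotopy equivalent $p$-manifolds, so $H_p(\Gamma\backslash M;\Z/2)\ne0$.

\begin{theorem}[Ishihara \cite{Ish}]\label{Ishihara}
The squared norm of the second fundamental form of a maximal submanifold of $\HH(V)$ is at most $pq$.
\end{theorem}

\subsection{The structure equations}
For $x\in M$ put $T_x:=T_xM$ and $W_x:=T_x^\perp\subset V$. The space $W_x$ is negative definite and contains $x$. Let $\sigma_x$ be the involution which is $1$ on $T_x$ and $-1$ on $W_x$. Then
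\[(v,w)_x:=\la\sigma_xv,w\ra\]
is a Euclidean inner product, for which the transpose of $Z\in\mf{so}(V)$ is $-\sigma_xZ\sigma_x$.

The trivial connection on $M\times V=T\oplus W$ decomposes as $D=\nabla+\Phi$. Here $\nabla$ preserves $T$, $W$ and the bilinear form, and it restricts to the Levi-Civita connection on $T$. For $X\in T_x$ the element $\Phi_X\in\mf{so}(V)$ anticommutes with $\sigma_x$. It is the derivative of the Gauss map in the sense that
\begin{equation}\label{Dsigma}
D_X\sigma=2\Phi_X\sigma .
\end{equation}
An element of $\mf{so}(V)$ which anticommutes with $\sigma_x$ is determined by its restriction to $T_x$.

For $X,Y\in T_x$ and $\xi\in W_x$ we write
\[B(X,Y):=\Phi_XY,\qquad A_\xi X:=\Phi_X\xi,\qquad\text{so that}\quad\la A_\xi X,Y\ra=-\la\xi,B(X,Y)\ra .\]
Then $B$ is the second fundamental form of $M$ in the flat space $V$. It is symmetric, and $\nabla B$ is totally symmetric by the Codazzi equation. Differentiating the position vector gives
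\begin{equation}\label{Position}
\nabla x=0,\qquad \Phi_Xx=X .
\end{equation}
Hence $B(X,Y)-\la X,Y\ra x$ is the second fundamental form of $M$ in $\HH(V)$. If $(e_i)$ is an orthonormal basis of $T_x$, then $M$ is maximal if and only if
\begin{equation}\label{Maximal}
\tr B=\sum_i\Phi_{e_i}e_i=px\qquad(x\in M).
\end{equation}
Equivalently, $\tr A_\xi=0$ for all $\xi\in W_x\cap x^\perp$.

\subsection{Examples}

\begin{example}[Products]
Let $V=V_1\oplus\dots\oplus V_r$ be an orthogonal sum, and let $M_i\subset\HH(V_i)$ be maximal of dimension $p_i\ge1$. By \eqref{Maximal} the \emph{product}
\[\Big\{\sum_i\sqrt{p_i/p}\;x_i\ \Big|\ x_i\in M_i\Big\}\]
is a maximal submanifold of $\HH(V)$.
\end{example}

\begin{example}[Convex cones]\label{Cones}
Let $\dim E=p$, and equip $V=E\oplus E^*$ with the quadratic form $(v,\xi)\mapsto-\xi(v)$. Then $\mathrm{GL}(E)$ is a subgroup of $\mathrm O(V)$. Let $C\subset E$ be a properly convex open cone with Koszul--Vinberg characteristic function $\chi$. The graph of $-\frac1p\,d\log\chi$ lies in $\HH(V)$, and its induced metric is the positive definite Hessian of $\frac1p\log\chi$. Consequently every group dividing $C$ is spacelike cocompact.
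\end{example}

\begin{example}[Standard symmetric submanifolds]\label{Standard}
Let $\mf l=\mf l_{-1}\oplus\mf l_0\oplus\mf l_1$ be a real simple Lie algebra, graded by the eigenvalues of $\ad e$ for some $e\neq0$. Let $\kappa$ be its Killing form, and let $\theta$ be a Cartan involution with $\theta e=-e$. Write $\mf l^{\pm}$ for the eigenspaces of $\theta$, and put
\[\mf k:=\mf l^+\cap\mf l_0,\quad W:=\mf l^-\cap\mf l_0,\quad T:=\mf l^+\cap(\mf l_{-1}\oplus\mf l_1),\quad\mf p:=\mf l^-\cap(\mf l_{-1}\oplus\mf l_1).\]
The operator $\ad e$ interchanges $T$ and $\mf p$, and $\kappa(e,e)=2p$ for $p:=\dim T$. The subalgebra $\mf k\oplus\mf p$ acts on $V:=T\oplus W$ and preserves the form $-\kappa/2p$, which is positive on $T$ and negative on $W$. Since $[\mf k,e]=0$ and $[\mf p,e]=T$, the orbit $M(\mf l,e)$ of $e$ under the corresponding connected group is a spacelike submanifold. We call it a \emph{standard symmetric submanifold}.

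For $Z\in\mf p$ we have $\Phi_{[Z,e]}=\ad Z$ at the point $e$. It follows that for $w\in W$,
\[\la\tr B,w\ra=-\tr(\ad w\,\ad e|_T)=-\tfrac12\kappa(w,e)=p\la e,w\ra ,\]
so $M(\mf l,e)$ is maximal.

The orbit of $e$ in the Euclidean space $(\mf l^-,\kappa/2p)$ under the group generated by $\ad\mf l^+$ is the \emph{standard embedding of an irreducible symmetric $R$-space}. Its tangent and normal spaces at $e$ are $\mf p$ and $W$. If we identify $\mf p$ with $T$ by $\ad e$, then its second fundamental form is $-B$.

The gradings in question were classified in \cite{KN}. For classical $\mf l$ the algebra $\mf k\oplus\mf p$ is one of
\begin{gather*}
\mf{so}(a,b),\quad \mf{su}(a,b),\quad \mf{sp}(a,b),\quad \mf{so}(n,\C),\quad \mf{sp}(2n,\C),\quad \mf{so}^*(2n),\quad \mf{sp}(2n,\R),\\
\mf{so}(a,1)\oplus\mf{so}(b,1),\quad \mf{sl}(n,\mathbb K)\oplus\R\quad(\mathbb K=\R,\C,\mathbb H).
\end{gather*}
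For exceptional $\mf l$ it is $\mf{sp}(2,2)$, $\mf{sl}(4,\mathbb H)$, $\mf f_{4(-20)}$, $\mf e_{6(-14)}$, $\mf e_{6(-26)}\oplus\R$ or $\mf e_{7(-25)}$.
\end{example}

\section{Construction of the Gauss algebra}\label{SecGauss}

From now on $M\subset\HH(V)$ is a maximal submanifold. We attach to it a reductive Lie algebra, show that for full $M$ this algebra is its own normalizer, and use it to split $M$ into irreducible factors.

\subsection{Definition and basic properties}

\begin{definition}
The \emph{Gauss algebra} $\mf h=\mf h(M)$ is the Lie subalgebra of $\mf{so}(V)$ generated by all $\Phi_X$ with $X\in T_x$ and $x\in M$. The corresponding connected subgroup of $\mathrm O(V)$ is denoted by $H$.
\end{definition}

By construction $\Aut(M)$ normalizes $\mf h$.

\begin{lemma}\label{Transport}
Let $x\in M$.
\begin{itemize}
\item[(i)] The $\nabla$-parallel transport along a path from $x$ to $y$ is an element $g\in H$. It satisfies $gx=y$ and $g\sigma_xg^{-1}=\sigma_y$.
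\item[(ii)] The involution $\sigma_x$ normalizes $\mf h$. Write $\mf h=\mf k_x\oplus\mf p_x$, where $\mf k_x$ commutes and $\mf p_x$ anticommutes with $\sigma_x$. Then $\mf p_x$ generates $\mf h$, and $\mf p_xx=T_x$.
\end{itemize}
\end{lemma}
\begin{proof}
Parallel transport along a path $c$ solves $\dot g=\Phi_{\dot c}\,g$ with $g(0)=1$, so it lies in $H$. Both the position vector and $\sigma$ are parallel. This proves (i).

Let $\mf p^0$ be the span of all elements $g^{-1}\Phi_Yg$, where $g$ is a parallel transport from $x$ to some $y$ and $Y\in T_y$. By (i) this is a subspace of $\mf h$ which anticommutes with $\sigma_x$. Let $\mf h^0$ be the Lie algebra that it generates. Along any path starting at $x$ we have $g^{-1}\dot g\in\mf p^0$, so $g$ normalizes $\mf h^0$. Hence $\Phi_Y\in g\mf p^0g^{-1}\subset\mf h^0$ for all $Y$, that is, $\mf h^0=\mf h$. This gives the first two claims of (ii), and the last one follows from \eqref{Position}.
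\end{proof}

In particular, $\mf h$ is closed under transposition with respect to $(\cdot,\cdot)_x$, and it is therefore reductive.

\begin{definition}
A subspace of $V$ is \emph{stable} if it is invariant under $\sigma_y$ for every $y\in M$. We call $M$ \emph{irreducible} if $0$ and $V$ are the only stable subspaces.
\end{definition}

By \eqref{Dsigma} and Lemma \ref{Transport}(i), a subspace is stable if and only if it is invariant under $\mf h$ and under a single $\sigma_x$. Stable subspaces are non-degenerate, and their orthogonal complements are stable. The span $V_M$ of $M$ contains every $T_y$, so it is stable and $V_M^\perp$ is negative definite. Each $\Phi_X$ maps $V_M^\perp$ into $V_M^\perp\cap T_x=0$. Thus $\mf h\subset\mf{so}(V_M)$, and irreducible submanifolds are full.

\subsection{Fixed vectors and the normalizer}

\begin{lemma}\label{Normalizer}
Assume that $M$ is full.
\begin{itemize}
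\item[(i)] No non-zero vector of $V$ is annihilated by $\mf h$.
\item[(ii)] If $Z\in\mf{so}(V)$ commutes with $\mf h$, then $Zx\in T_x$ and $Z=\Phi_{Zx}$ for every $x\in M$.
\item[(iii)] The normalizer of $\mf h$ in $\mf{so}(V)$ is $\mf h$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) If $\mf hv=0$, then \eqref{Maximal} gives $p\la v,x\ra=-\sum_i\la\Phi_{e_i}v,e_i\ra=0$ for all $x\in M$. Hence $v=0$.

(ii) Since $\sigma_x$ normalizes $\mf h$, it also normalizes the centralizer of $\mf h$. We may thus assume that $Z$ either commutes or anticommutes with $\sigma_x$. In both cases
\[ZX=Z\Phi_Xx=\Phi_XZx\qquad(X\in T_x).\]
In the first case $Zx\in W_x$, and $Z|_{T_x}=A_{Zx}$ is both skew-symmetric and symmetric. So $\ker Z$ contains $T_x$. This kernel is $\mf h$-invariant, hence it contains $x$ by \eqref{Maximal}, and then it contains $Hx\supset M$. Therefore $Z=0$. In the second case $Zx\in T_x$, and $ZX=\Phi_{Zx}X$ by the symmetry of $B$. Therefore $Z=\Phi_{Zx}$.

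(iii) The trace form is non-degenerate on $\mf h$, because $\mf h$ is closed under transposition. So $\mf{so}(V)=\mf h\oplus\mf h^\perp$ with $[\mf h,\mf h^\perp]\subset\mf h^\perp$. An element of $\mf h^\perp$ which normalizes $\mf h$ must centralize $\mf h$. By (ii) it lies in $\mf h$, and so it vanishes.
\end{proof}

\subsection{Irreducible factors}

\begin{proposition}\label{Decomp}
Assume that $M$ is full. Then there are only finitely many minimal non-zero stable subspaces $V_1,\dots,V_r$, and $V$ is their orthogonal direct sum. Moreover, $M$ is the product of irreducible maximal submanifolds $M_i\subset\HH(V_i)$, and $\mf h(M)=\bigoplus_i\mf h(M_i)$.
\end{proposition}
\begin{proof}
Choose an orthogonal decomposition $V=\bigoplus V_i$ into minimal non-zero stable subspaces. The projections $\pi_i$ commute with $\sigma$ and $\Phi$, so they are $\nabla$-parallel. Thus $T$ is the orthogonal sum of the parallel distributions $T_i:=T\cap V_i$, whose ranks we denote by $p_i$. If $p_i$ were $0$, then every $\Phi_X$ would annihilate $V_i$, contrary to Lemma \ref{Normalizer}(i).

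By de Rham's theorem $M$ is a Riemannian product $\prod N_i$ with $TN_i=T_i$. The map $\pi_i|_M$ factors through an isometric immersion $f_i:N_i\to V_i$. The section $x\mapsto\pi_ix$ of $W$ is parallel, so $\la f_i,f_i\ra=-r_i^2$ is constant. Since $\Phi$ preserves each $V_j$ and $B$ is symmetric, we have $B(T_i,T_j)\subset V_i\cap V_j$. Hence \eqref{Maximal} splits into the equations $\tr(B|_{T_i})=pf_i$. Pairing with $f_i$ gives $pr_i^2=p_i$. It follows that $M_i:=r_i^{-1}f_i(N_i)$ is a maximal submanifold of $\HH(V_i)$, and that $M$ is the product of the $M_i$.

The restriction of $\sigma_x$ to $V_i$ is the involution of $M_i$ at the point $r_i^{-1}\pi_ix$. So $M_i$ is irreducible, and \eqref{Dsigma} shows that $\mf h(M)=\bigoplus\mf h(M_i)$.

Finally, let $U$ be any stable subspace. As $\mf h$ is closed under transposition, it annihilates the $(\cdot,\cdot)_x$-orthogonal complement of $\mf hU$ in $U$. By Lemma \ref{Normalizer}(i) we get
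\[U=\mf hU=\sum_i\mf h(M_i)U\subset\bigoplus_i(U\cap V_i).\]
Thus $U$ is a sum of some of the $V_i$.
\end{proof}

\section{Classification of Gauss algebras}\label{SecClass}

We now prove Theorem \ref{Berger}, so $M$ is irreducible throughout this section. By Lemma \ref{Transport} it is contained in a single $H$-orbit. In the first subsection we show that this orbit is open in $\HH(V)$ unless $B$ is parallel. The remaining subsections treat these two possibilities in turn.

\subsection{The dichotomy}

\begin{proposition}\label{Dichotomy}
Either $\nabla B=0$, or $\mf hx=x^\perp$ for all $x\in M$. If $q\le1$, then the second alternative holds.
\end{proposition}
\begin{proof}
Put $W'_x:=\mf k_xx\subset W_x$, and let $W''_x$ be its orthogonal complement in $W_x$. Then $x\in W_x''$ and $\mf hx=T_x\oplus W'_x$. By Lemma \ref{Transport}(i), $W'$ and $W''$ are parallel subbundles of $W$. Let $\mathcal A_x\subset\mathrm{End}(T_x)$ be the associative algebra generated by the operators $A_\eta$ with $\eta\in W''_x$. It contains $A_x=1$ and is closed under transposition, so it is semisimple.

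\emph{Step 1: The restriction of $A$ to $W''$ is parallel.} Let $\eta\in W''_x$, $Z\in\mf p_x$ and $Y\in T_x$. Since $[Z,\Phi_Y]\in\mf k_x$, the vector $[Z,\Phi_Y]x=ZY-B(Y,Zx)$ is orthogonal to $\eta$. As $Y$ is arbitrary, this says that
\begin{equation}\label{Orbit}
Z\eta=A_\eta(Zx)\qquad(\eta\in W_x'',\ Z\in\mf p_x).
\end{equation}
Let $g$ be a parallel transport from $x$ to $y$, and let $X\in T_x$. The element $g\Phi_Xg^{-1}\in\mf p_y$ maps $y$ to $gX$. Applying \eqref{Orbit} at $y$ we find $A_{g\eta}(gX)=gA_\eta X$, as claimed. In particular, the bundle of algebras $\mathcal A$ is parallel.

\emph{Step 2: For $\xi\in W'_x$ the operator $A_\xi$ commutes with $\mathcal A_x$.} Let $X,Y\in T_x$. The element $[\Phi_X,\Phi_Y]\in\mf k_x$ annihilates $x$ because $B$ is symmetric. It therefore preserves $\mf k_xx=W'_x$. For $\eta\in W''_x$ we obtain
\[0=\la[\Phi_X,\Phi_Y]\xi,\eta\ra=\la A_\xi X,A_\eta Y\ra-\la A_\xi Y,A_\eta X\ra=\la[A_\eta,A_\xi]X,Y\ra .\]

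\emph{Step 3: The algebra $\mathcal A_x$ is simple.} We follow the proof of Moore's lemma \cite{Moo}. Suppose that $\mathcal A_x$ has a central idempotent other than $0$ and $1$. Central idempotents of an algebra closed under transposition are orthogonal projections. There are only finitely many of them and $M$ is simply connected, so our idempotent extends to a parallel field of central idempotents. We obtain a parallel orthogonal splitting $T=T_1\oplus T_2$, and hence a Riemannian product decomposition $M=N_1\times N_2$.

By Step 2 every operator $A_\xi$ with $\xi\in W$ preserves this splitting, so $B(T_1,T_2)=0$. The mixed derivatives of the inclusion $M\to V$ therefore vanish, and the inclusion has the form
\[(u_1,u_2)\mapsto f_1(u_1)+f_2(u_2).\]
Let $U_i\subset V$ be the span of the images of all differentials of $f_i$. These spaces are non-zero, and they are orthogonal to each other because $u_1$ and $u_2$ vary independently. At every $y\in M$ the space $U_1$ contains $T_{1,y}$ and is orthogonal to $T_{2,y}$, so it is invariant under $\sigma_y$. This contradicts irreducibility.

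\emph{Step 4: If $\mathcal A_x$ is not commutative, then $\nabla B=0$.} By Step 1 the tensor $\nabla B$ takes values in $W'$. Fix $\xi\in W_x'$ and consider the totally symmetric form
\[c(X,Y,Z):=\la(\nabla_XA)_\xi Y,Z\ra=-\la\xi,(\nabla_XB)(Y,Z)\ra .\]
Differentiating the conclusion of Step 2 and using Step 1, we see that $(\nabla_XA)_\xi$ commutes with $A_\eta$ for $\eta\in W''_x$. Hence such an $A_\eta$ may be moved from any argument of $c$ to any other. For two operators $S,S'$ of this kind we get
\[c(SS'X,Y,Z)=c(X,SY,S'Z)=c(S'SX,Y,Z).\]
So the subspace $\{X\mid c(X,\cdot,\cdot)=0\}$ is $\mathcal A_x$-invariant and contains the image of $[S,S']$. By assumption one of these commutators is non-zero, and by Step 3 it generates $\mathcal A_x$ as a two-sided ideal. Thus $c=0$. Since $\mathcal A$ is parallel, the same argument applies at every point.

\emph{Step 5: If $\mathcal A_x$ is commutative, then $\mf hx=x^\perp$.} A simple algebra generated by commuting symmetric operators consists of scalars. Let $\eta\in W_x''\cap x^\perp$. Then $A_\eta$ is a traceless scalar, so $A_\eta=0$. By \eqref{Orbit} we have $\mf p_x\eta=0$. Hence $\mf h\eta=0$ by Lemma \ref{Transport}(ii), and $\eta=0$ by Lemma \ref{Normalizer}(i). Thus $W''_x=\R x$, which is the claim.

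If $q\le1$, then $\mathcal A_x$ is generated by the identity and at most one further operator, so Step 5 applies.
\end{proof}

\subsection{The parallel case}
Here we rely on the following classification.

\begin{theorem}[Ferus \cite{Fer}]\label{Ferus}
A connected submanifold of Euclidean space with parallel second fundamental form is congruent, inside its affine span, to an open part of an extrinsic product of a Euclidean space and of rescaled standard embeddings of irreducible symmetric $R$-spaces.
\end{theorem}

To apply it we pass to the compact dual. Fix $x\in M$ and put
\begin{equation}\label{Dual}
V^c:=iT_x\oplus W_x\subset V\otimes\C,\qquad\mf u:=\mf k_x\oplus i\mf p_x .
\end{equation}
The complex bilinear extension of $-\la\cdot,\cdot\ra$ is a Euclidean inner product on $V^c$. The Lie algebra $\mf u$ is contained in $\mf{so}(V^c)$ and is normalized by $\sigma_x$. Let $U$ be the corresponding connected group.

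\begin{proposition}\label{Parallel}
If $\nabla B=0$, then $M=Hx$, and $M$ is congruent to a standard symmetric submanifold.
\end{proposition}
\begin{proof}
Since $\Phi$ is parallel, the proof of Lemma \ref{Transport} shows that $\mf h$ is generated by $\Phi(T_x)$. The curvature of $\nabla$ is $R(X,Y)=-[\Phi_X,\Phi_Y]$, and it annihilates the parallel tensor $\Phi$. This means that
\[[R(X,Y),\Phi_Z]=\Phi_{R(X,Y)Z}.\]
Hence $\mf p_x=\Phi(T_x)$ and $\mf k_x=[\mf p_x,\mf p_x]$, and the symmetry of $B$ gives $\mf k_xx=0$. So the connected orbit $Hx$ is $p$-dimensional and spacelike. It contains the complete submanifold $M$, and thus equals $M$. As $x=\frac1p\tr B$, it follows that $M$ is determined up to congruence by the triple $(T_x,W_x,B)$.

The orbit $Ux\subset V^c$ has tangent space $iT_x$ and normal space $W_x$ at $x$. Its second fundamental form there is $(iX,iY)\mapsto-B(X,Y)$. The reflection $-\sigma_x$ in the normal space fixes $x$ and normalizes $U$, so it preserves the orbit. The covariant derivative of the second fundamental form therefore vanishes at $x$, and by homogeneity it vanishes everywhere.

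Theorem \ref{Ferus} now splits $V^c$ orthogonally, with one summand for each factor and one for the complement of the affine span. Each summand is invariant under $\sigma_x$ and under all $i\Phi_X$ with $X\in T_x$, so it corresponds to a stable subspace of $V$. Hence only one summand is non-zero. Since $B\ne0$, it belongs to an irreducible symmetric $R$-space. By Example \ref{Standard}, the triple $(T_x,W_x,B)$ is isomorphic to that of some $M(\mf l,e)$, up to multiplying $B$ by a positive constant. This constant is $1$, because $\tr B$ has length $p$ in both cases.
\end{proof}

\subsection{The case of an open orbit}

\begin{theorem}[Montgomery--Samelson \cite{MS}, Borel \cite{Bor}]\label{Spheres}
A compact connected subgroup of $\mathrm{SO}(n)$, $n\geq2$, which is transitive on the unit sphere is conjugate in $\mathrm O(n)$ to one of the following:
\begin{itemize}
\item[(1)] $\mathrm{SO}(n)$;
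\item[(2)] $\mathrm U(m)$ or $\mathrm{SU}(m)$, with $n=2m$;
\item[(3)] $\mathrm{Sp}(m)$, $\mathrm{Sp}(m)\mathrm U(1)$ or $\mathrm{Sp}(m)\mathrm{Sp}(1)$, with $n=4m\geq8$;
\item[(4)] $\mathrm G_2$, with $n=7$;
\item[(5)] $\mathrm{Spin}(7)$ or $\mathrm{Spin}(9)$ in the spin representation, with $n=8$ or $n=16$.
\end{itemize}
\end{theorem}

\begin{proposition}\label{Open}
If $\mf hx=x^\perp$, then {\rm(b)} or {\rm(c)} of Theorem \ref{Berger} holds.
\end{proposition}
\begin{proof}
In the notation of \eqref{Dual}, the space $\mf ux$ is the orthogonal complement of $x$ in $V^c$. So $Ux$ is open in the unit sphere. An open orbit of a group of isometries is also closed, hence $U$ is transitive on the sphere. In particular, $U$ is irreducible. By Schur's lemma the center of $\mf u$ is either trivial or spanned by a complex structure. It follows that $U$ is compact, and Theorem \ref{Spheres} applies.

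Define $\Psi_{iX}:=i\Phi_X\in\mf u$ for $X\in T_x$. This operator anticommutes with $\sigma_x$ and maps $x$ to $iX$, and $\Psi_{iX}(iY)=-B(X,Y)$ is symmetric in $X$ and $Y$. By Proposition \ref{Exclusion} these properties exclude the cases (3), (4) and (5). In case (1) we have $\mf h=\mf{so}(V)$, which is (b).

Consider case (2). The algebras $\mf u$ and $\mf h$ have the same complexification, so the centralizer of $\mf h$ in $\mf{so}(V)$ contains some $J\ne0$. By Lemma \ref{Normalizer}(ii) we have $J\in\mf p_x$. Thus $\mf h$ has non-trivial center, which forces $U=\mathrm U(m)$ and $\dim\mf h=m^2$.

The operator $J$ is symmetric for $(\cdot,\cdot)_x$, and the eigenspaces of $J^2$ are stable. After rescaling we therefore have $J^2=1$. The two eigenspaces of $J$ are isotropic and dual to each other. This identifies $V$ with $E\oplus E^*$ as in Example \ref{Cones}, where $\dim E=m=p$. The centralizer of $J$ in $\mf{so}(V)$ is $\mf{gl}(E)$, and comparing dimensions gives $\mf h=\mf{gl}(E)$.

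It remains to find the cone. The vector field $y\mapsto Jy$ is tangent to the closed submanifold $M$ by Lemma \ref{Normalizer}(ii). Hence $M$ is invariant under $(v,\xi)\mapsto(tv,t^{-1}\xi)$ for $t>0$. Since $E$ and $E^*$ are isotropic, the projections of $M$ to $E$ and to $E^*$ are local diffeomorphisms, and they are injective by \eqref{Chord}. Their images $C$ and $C'$ are open cones. For $(v,\xi),(v',\xi')\in M$, the inequality \eqref{Chord} gives
\begin{equation}\label{Monotone}
(\xi-\xi')(v-v')\le0,\qquad\text{that is,}\qquad\xi'(v)+\xi(v')\ge2 .
\end{equation}
Replacing $(v,\xi)$ by $(tv,t^{-1}\xi)$ and letting $t\to\infty$, we get $\xi'(v)\geq0$. So $C$ lies in the dual cone of $C'$, which contains no line because $C'$ is open.

By \eqref{Monotone} the map $v\mapsto-\xi$ on $C$ is a monotone operator. It is maximal monotone: since $M$ is an entire graph over a positive definite $p$-plane, every point of $V\setminus M$ differs from some point of $M$ by a negative vector. By Minty's theorem \cite{Min}, the domain of a maximal monotone operator in finite dimensions lies between a convex set and its closure. Being open, $C$ is therefore convex. This proves (c).
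\end{proof}

Theorem \ref{Berger} follows from Propositions \ref{Dichotomy}, \ref{Parallel} and \ref{Open}.

\section{Zariski closures and the structure of discrete groups}\label{SecZar}

We now bring in a discrete group. We first show that its Zariski closure contains $H$. Combined with the computation of the normalizer, this determines the closure, and the corollaries follow.

\subsection{The density theorem}\label{SubsecDensity}

\begin{proposition}\label{Density}
Let $M$ be a maximal submanifold, and let $\Gamma<\Aut(M)$ be a discrete subgroup such that $\Gamma\backslash M$ has finite volume. Then the Zariski closure $G$ of $\Gamma$ contains $H$.
\end{proposition}
\begin{proof}
By Chevalley's theorem, and since $V\cong V^*$, the group $G$ is the stabilizer in $\mathrm O(V)$ of a line $\R w$ in a finite direct sum $F$ of tensor powers of $V$. The inner products $(\cdot,\cdot)_x$ and the decomposition $D=\nabla+\Phi$ pass to $M\times F$. The connection $\nabla$ is metric there, and each $\Phi_X$ acts as a symmetric operator. The constant section $w$ satisfies $\nabla_Xw=-\Phi_Xw$.

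Let $(e_i)$ be an orthonormal basis of $T_x$. For $Y\in T_x$, the Codazzi equation together with \eqref{Position} and \eqref{Maximal} gives
\[\sum_i(\nabla_{e_i}\Phi)_{e_i}Y=\nabla_Y\tr B=0 .\]
Hence $\sum_i(\nabla_{e_i}\Phi)_{e_i}=0$. For the function $f(x):=(w,w)_x$ we deduce
\[df(X)=-2(\Phi_Xw,w),\qquad\Delta f=4\sum_i|\Phi_{e_i}w|^2 ,\]
where $\Delta$ is the trace of the Hessian. Thus $u:=\log f$ satisfies
\begin{equation}\label{Bochner}
\Delta u=\frac4{|w|^4}\sum_i\Big(|\Phi_{e_i}w|^2|w|^2-(\Phi_{e_i}w,w)^2\Big)\ge0 .
\end{equation}

Each $\gamma\in\Gamma$ multiplies $w$ by a scalar, so $u\circ\gamma-u$ is constant and $du$ is $\Gamma$-invariant. By Theorem \ref{Ishihara} there is a constant $c$ with $|du|\le c$. Fix $x_0\in M$. For $R>0$ let $\psi_R$ be the function $2-d(\cdot,\Gamma x_0)/R$, truncated to the interval $[0,1]$. It is $R^{-1}$-Lipschitz and has compact support in the orbifold $\Gamma\backslash M$. Therefore
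\[0\le\int_{\Gamma\backslash M}\psi_R\,\Delta u=-\int_{\Gamma\backslash M}\la d\psi_R,du\ra\le\frac cR\operatorname{vol}(\Gamma\backslash M).\]
Letting $R\to\infty$ we obtain $\Delta u=0$. So equality holds in each of the Cauchy--Schwarz inequalities in \eqref{Bochner}. This means that $\Phi_Xw\in\R w$ for every tangent vector $X$ of $M$. Hence all $\Phi_X$ lie in the Lie algebra of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Closure}]
Let $\mf g$ be the Lie algebra of the Zariski closure. The group $\Gamma$ preserves $V_M$ and normalizes $\mf h$. Both conditions are algebraic, so they hold for $\mf g$ as well. Proposition \ref{Density} and Lemma \ref{Normalizer}(iii) now give
\[\mf h\subset\mf g\subset\mf h\oplus\mf{so}(V_M^\perp).\]
Hence $\mf g=\mf h\oplus(\mf g\cap\mf{so}(V_M^\perp))$, and we conclude by Proposition \ref{Decomp}.
\end{proof}

\subsection{Proofs of Corollaries \ref{CorProduct}--\ref{CorAdS}}\label{SubsecCor}
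By Subsection \ref{SubsecGraphs} we may assume in all three proofs that $\Gamma$ acts cocompactly on a maximal submanifold $M$.

\begin{proof}[Proof of Corollary \ref{CorProduct}]
We pass to subgroups of finite index whenever this is convenient. Once $\Gamma$ is torsion-free, its restriction to $V_M$ is faithful and discrete, so we may assume that $M$ is full. By Theorem \ref{Closure} we may further assume that $\Gamma\subset H_1\times\dots\times H_r$. Put $L_i:=\Aut(M_i)\cap H_i$. The group $L:=\prod L_i$ acts properly on $M$, so $\Gamma$ is a cocompact lattice in $L$. The Lie algebra of $L_i$ is normalized by $\Gamma$, hence by its Zariski closure. It is thus an ideal of $\mf h(M_i)$.

If $M_i$ has parallel second fundamental form, then $L_i=H_i$. By Lemmas \ref{Transport}(ii) and \ref{Normalizer}(ii), this is the direct product of a vector group and a semisimple group without compact factors.

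Otherwise $M_i$ is not totally geodesic, so $2\le\dim M_i<\dim\HH(V_i)$, and we are in case (b) or (c). In case (b) every non-zero ideal of $\mf{so}(V_i)$ has open orbits in $\HH(V_i)$; this includes the two simple ideals of $\mf{so}(2,2)$. Hence $D_i:=L_i$ is discrete. In case (c) the ideal $\mf{sl}(E)$ has open orbits, while the positive scalars preserve $M_i$. Hence $L_i=\R_{>0}\times D_i$ with $D_i<\mathrm{SL}(E)$ discrete.

In case (b) the group $D_i$ acts cocompactly on $M_i$, and in case (c) it acts cocompactly on the projectivized cone. By Theorem \ref{Closure} it is Zariski dense in $\mathrm{SO}_0(V_i)$ or $\mathrm{SL}(E)$ respectively. These properties pass to subgroups of finite index.

We have shown that $L=\R^k\times S\times D$, where $S$ is connected and semisimple without compact factors, and $D=\prod D_i$ is discrete. The group $\Gamma_0:=\Gamma\cap(\R^k\times S)$ is a cocompact lattice in $\R^k\times S$. By the Borel density theorem its commutator subgroup is Zariski dense in $S$. This commutator subgroup is also discrete, so its normalizer $\Lambda'$ in $S$ is discrete. The projection $Q$ of $\Gamma$ to $S\times D$ is cocompact and lies in the discrete group $\Lambda'\times D$. Consequently $\Lambda'$ is a cocompact lattice in $S$, the group $Q$ has finite index in $\Lambda'\times D$, and $Z:=\Gamma\cap\R^k$ is a lattice in $\R^k$.

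The projection of $\Gamma$ to $\R^k$ is a finitely generated abelian group containing $Z$. It therefore has a subgroup of finite index of the form $Z\oplus Z'$. The preimage of this subgroup in $\Gamma$ is $Z\times\Gamma'$, where $\Gamma'$ is the preimage of $Z'$. The group $\Gamma'$ embeds in $\Lambda'\times\prod D_i$ with finite index. So it contains with finite index the product of its intersections with the factors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorDense}]
We use the decomposition from the previous proof, in which all the groups $D_i$ are infinite. If there were no factor $D_i$, then $\Gamma$ would be virtually $\Z^k\times\Lambda$. As $p\geq2$, this is excluded by the hypothesis. The hypothesis then also shows that there is exactly one factor $D_i$, that $k=0$, and that $S$ is trivial. Hence $M$ is irreducible in $V_M$, of type (b), and not totally geodesic. Theorem \ref{Closure} completes the proof.
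\end{proof}

\begin{proof}[Proof of Corollary \ref{CorAdS}]
If $M$ is not full, then it is a totally geodesic copy of hyperbolic $p$-space and $V_M^\perp$ is a line. This gives $\mathrm{SO}_0(p,1)$. If $M$ is full and reducible, then it has two factors, which span spaces of signatures $(a,1)$ and $(p-a,1)$. This gives $\mathrm{SO}_0(a,1)\times\mathrm{SO}_0(p-a,1)$.

If $M$ is irreducible, then Propositions \ref{Dichotomy} and \ref{Open} show that (b) or (c) holds. In case (c) we would have $\dim E=2$, and a Zariski dense subgroup of $\mathrm{GL}(E)$ would preserve a properly convex cone. This is impossible, since such a group permutes the two boundary rays of the cone. Hence (b) holds, which gives $\mathrm{SO}_0(p,2)$.
\end{proof}

\appendix
\section{Complements on transitive groups of spheres}\label{AppSpheres}

Let $F$ be a Euclidean vector space and $\mf u\subset\mf{so}(F)$ a subalgebra. Let $\sigma$ be an orthogonal involution normalizing $\mf u$, with eigenspaces $T\ne0$ and $W$ for the eigenvalues $1$ and $-1$. Assume that we are given a vector $x\in W$ and a linear map $\Psi:T\to\mf u$ such that
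\begin{equation}\label{Data}
\sigma\Psi_X=-\Psi_X\sigma,\qquad\Psi_XY=\Psi_YX,\qquad\Psi_Xx=X\qquad(X,Y\in T).
\end{equation}

\begin{lemma}\label{Forms}
Every $\mf u$-invariant alternating form $\varphi$ of degree $k\ge1$ on $F$ vanishes on $T$.
\end{lemma}
\begin{proof}
For $X_1,\dots,X_k\in T$, invariance under $\Psi_{X_1}$ gives
\[\varphi(X_1,\dots,X_k)+\sum_{j=2}^k\varphi(x,X_2,\dots,\Psi_{X_1}X_j,\dots,X_k)=0 .\]
The $j$-th summand is symmetric in $X_1$ and $X_j$. The whole sum therefore disappears when we antisymmetrize in $X_1,\dots,X_k$.
\end{proof}

\begin{proposition}\label{Exclusion}
Under the assumptions \eqref{Data}, $\mf u$ is not the Lie algebra of any of the groups in {\rm(3)}, {\rm(4)} or {\rm(5)} of Theorem \ref{Spheres}.
\end{proposition}
\begin{proof}
\emph{Case (3).} The involution $\sigma$ normalizes $\mf{sp}(m)$, which is the only simple ideal of $\mf u$ of dimension greater than $3$. Hence it also normalizes the centralizer $\mf{sp}(1)$ of this ideal, and it acts there as a rotation by $0$ or $\pi$. We can thus choose the complex structures $I,J,K\in\mf{sp}(1)$ so that $\sigma$ commutes with $I$, and so that $\sigma$ either commutes with both $J$ and $K$ or anticommutes with both. Their K\"ahler forms give the $\mf u$-invariant $4$-form
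\[\Omega=\omega_I^2+\omega_J^2+\omega_K^2 .\]
In the commuting case $T$ contains a quaternionic line, on which $\Omega\ne0$. In the anticommuting case $J$ and $K$ interchange $T$ and $W$. Then $\dim T=2m\ge4$, the forms $\omega_J$ and $\omega_K$ vanish on $T$, and $\omega_I$ is non-degenerate on $T$. Again $\Omega|_T\ne0$. Both cases contradict Lemma \ref{Forms}.

\emph{Case (4).} The invariant $3$-form $\varphi$ is unique up to scale, so one of $\pm\sigma$ preserves it. This element is a non-trivial involution in $\mathrm G_2$. The fixed algebra of a non-trivial involutive automorphism of the octonions is a quaternion algebra. Hence $T$ is either an associative $3$-plane or the orthogonal complement of one. So $\varphi$ or $*\varphi$ restricts to a volume form on $T$, contrary to Lemma \ref{Forms}.

\emph{Case (5).} Here $\mf u\cong\mf{so}(k)$ with $k\in\{7,9\}$. An orthonormal basis $(\gamma_a)$ of $\R^k$ gives rise to operators $\gamma_{ab}=\gamma_a\gamma_b$ on $F$, for $a\neq b$, which span $\mf u$ and have square $-1$. Two of them anticommute if their index pairs share exactly one element, and they commute otherwise.

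Since $k$ is odd, all automorphisms of $\mf{so}(k)$ are inner. Conjugation by $\sigma$ is a non-trivial involution of $\mf u$. For a suitable basis there is therefore a partition $\{1,\dots,k\}=R\sqcup S$ into non-empty sets such that the $(-1)$-eigenspace of this involution is spanned by the $\gamma_{ab}$ with $a\in R$ and $b\in S$, while the remaining $\gamma_{ab}$ are fixed. As $k\notin\{2,5,8\}$, we may assume that $r:=|R|\notin\{1,4\}$.

Let $a\in R$ and $b\in S$. Among the $\gamma_{cd}$ with $c<d$ in $R$, exactly $r-1$ anticommute with $\gamma_{ab}$, and the other $\binom{r-1}2$ commute with it. Consequently
\[\sum_{\substack{c,d\in R\\ c<d}}\gamma_{cd}\Psi_X\gamma_{cd}=\tfrac12(r-1)(4-r)\,\Psi_X\qquad(X\in T).\]
Let $(e_i)$ be an orthonormal basis of $T$. Each $\gamma_{cd}$ in this sum restricts to a skew-symmetric operator on $T$, whereas $\Psi_XY$ is symmetric in $X$ and $Y$. Hence $\sum_i\Psi_{e_i}\gamma_{cd}e_i=0$. Applying $\gamma_{cd}$ and summing over $c<d$, we find $\sum_i\Psi_{e_i}e_i=0$. But by \eqref{Data} the inner product of this vector with $x$ is $-\dim T\neq0$, a contradiction.
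\end{proof}

\end{document}
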